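\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{parskip}
\usepackage[textwidth=14.5cm, textheight=22cm]{geometry}
\usepackage[bookmarksnumbered]{hyperref}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\bcal}{\mathcal{B}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\ofr}{\mathfrak{o}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\hfr}{\mathfrak{h}}
\newcommand{\sfr}{\mathfrak{s}}
\newcommand{\That}{\widehat{T}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\tot}{Tot}
\DeclareMathOperator{\map}{Map}
\DeclareMathOperator{\conn}{conn}
\DeclareMathOperator{\hdim}{hdim}
\DeclareMathOperator{\h}{H}

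\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\title{Orthogonal Calculus at a Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that, after completion at a prime, the Taylor towers of a large class of
functors $F$ from vector spaces to spaces depend only on the space at which they are evaluated.
That is, the tower at $V$ is pro-isomorphic to the Bousfield--Kan tower of $F(V)$ with respect
to stable homotopy, by an explicit reindexing which works in all degrees at once.
This applies to Stiefel manifolds, to $O/O(V)$ and to the Goodwillie tower of every connected
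space. In particular, the completed Goodwillie tower of every connected infinite loop space is
pro-constant. At the prime $2$ we also show that the spectral sequence of the orthogonal tower
of $BO(V)$ at $V=\rr$ collapses at the third page, and not at the second.
\end{abstract}

\section{Introduction}
The orthogonal calculus of Weiss \cite{weiss95} approximates a functor $F$ from inner product
spaces to based spaces by a tower of polynomial functors $T_nF$.
Barnes \cite{barnes} developed a rational form of the theory, in which the layers become
algebraic objects, and Taggart \cite{taggart} has studied other localisations.
A description of the layers does not tell us how they cancel against each other.
The question is already serious for the basic example $V \mapsto BO(V)$.
Rationally its tower stops at the second stage, but there are infinitely many further layers,
all of them torsion.

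In this paper we identify whole towers at a prime $p$, up to reindexing.
Let $Q=\Omega^\infty\Sigma^\infty$ and let $A_sX$ be the $s^{th}$ stage of the $p$-complete
Bousfield--Kan tower of a connected space $X$ with respect to $Q$.
Suppose that the connectivity of $F(V)$ grows at least as fast as $\dim V$ and that
$\Sigma^\infty F$ is $c$-polynomial. After $p$-completion we construct maps
\[
T_{cp^{s+1}}F(V) \lra A_s(F(V)) \lra T_{s+1}F(V)
\]
which are inverse pro-isomorphisms. Thus the tower at $V$, which is built from the values of $F$
on all larger vector spaces, is determined by the single space $F(V)$.
The case $c=1$ includes the Goodwillie tower $\{P_nX\}$ of any connected space.
The functor $O/O(V)$, which carries all the positive layers of $BO(V)$, does not have a polynomial
suspension spectrum. We prove that it nevertheless satisfies the conclusion with $c=2$.

It follows that these towers degenerate whenever $F(V)$ is an infinite loop space.
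For instance, if $X$ is any connected infinite loop space, then $P_{p^n}X \to P_nX$ factors
through $X$ after $p$-completion. For $BO$ at the prime $2$ we obtain a linear bound:
the map $T_{4n}BO(\rr) \to T_nBO(\rr)$ is zero on all higher homotopy groups.

Arone and Kankaanrinta \cite{AK98} compared the limits of the Goodwillie and Bousfield--Kan
towers. For a simply connected space, connectivity estimates show that the two towers agree in
a range of degrees which grows with the stage. The content of our theorem is that no restriction
on degrees is needed. The principal earlier result of this kind is the collapse of the Goodwillie
tower of the circle, proved by Behrens \cite{behrens} for $p=2$ and by Kuhn \cite{kuhn} for all
$p$, in connection with the Whitehead conjecture; see also Nervo \cite{nervo}.
Arone and Lesh \cite{AL10} proposed an analogue for $BU(V)$.
The proofs for the circle calculate the connecting maps in homology. They give a better bound
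than ours for that space, but rely on the special form of its layers.

The main difficulty is that the layers for a general space, or for $BO(V)$, are spread over
several cosimplicial degrees of the resolution. We bound these degrees by studying fixed points
in partition complexes and in complexes of direct sum decompositions.
The idea of approaching such collapse results through Bredon homology is due to Arone, Dwyer and
Lesh \cite{ADL16}, who prove a vanishing theorem for partition complexes with coefficients of the
kind that arise from odd spheres. They also applied the Segal conjecture to Taylor towers in
\cite{ADL08}. We combine the Segal conjecture with arguments from Bondarko's theory of weight
structures \cite{bondarko}, which spares us from calculating any connecting maps.

\paragraph{Organisation}
Section \ref{sec:towers} introduces the two towers and lists the results that we quote.
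The theorems are stated in Section \ref{sec:main}, along with some examples.

The remaining sections contain the proofs. Section \ref{sec:fixed} has the fixed point estimates
and Section \ref{sec:borel} converts them into statements about spectra with a group action.
In Section \ref{sec:resolution} we apply these to the derivatives of the resolution.
Section \ref{sec:compare} constructs the comparison maps and treats $BO$ at the prime $2$.

\section{The two towers}\label{sec:towers}
All limits and colimits are homotopy limits and colimits, and $p$ is a fixed prime.
We write $D$ for Spanier--Whitehead duality. The Lie algebras of $G$, $H$ and $O(W)$ are $\gfr$,
$\hfr$ and $\ofr(W)$. For a based space or spectrum $K$ we let $\conn K$ and $\hdim K$ be the
infimum and supremum of the set of $i$ with $\widetilde{\h}_i(K;\ff_p) \neq 0$.

\subsection{Orthogonal calculus}
We use the following facts from \cite{weiss95, weiss98, barnesoman}.
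\begin{enumerate}
\item[(T1)] The fibre of $T_nF \to T_{n-1}F$ is $\Omega^\infty \dd_nF$, where
$\dd_nF(V)=(\Theta_nF \wedge S^{nV})_{hO(n)}$ and $S^{nV}=S^{\rr^n \otimes V}$.
The functors $T_n$ and $\Theta_n$ preserve finite limits.
\item[(T2)] If $T_0F \simeq \ast$, there is a natural fibre sequence
$T_nF \to T_{n-1}F \to \Omega^\infty\Sigma\dd_nF$.
\item[(T3)] If $F(V) \to F'(V)$ is $((n+1)\dim V-b)$-connected for a constant $b$,
then $T_nF \to T_nF'$ is an equivalence.
\end{enumerate}
The corresponding facts hold in Goodwillie calculus \cite{goodwillie}.
We write $P_nX$ for the $n$-excisive approximation of the identity functor at a based space $X$.
Its layers are $\Omega^\infty(\partial_n \wedge X^{\wedge n})_{h\Sigma_n}$.
If $X$ is $k$-connected with $k \geqslant 1$, then $X \to P_nX$ is $((n+1)k+1)$-connected.

\begin{definition}
Let $c \geqslant 1$. A functor $F$ from inner product spaces to based spaces has
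\textbf{stable degree at most $c$} if $\Sigma^\infty F$ is $c$-polynomial and
$F(V)$ is $(\dim V-b)$-connected for some constant $b$.
\end{definition}

The next lemma is a standard kind of comparison, see \cite{barneseldred} for related results.

\begin{lemma}\label{lem:interleave}
If $F$ has stable degree at most $c$, then there are maps
$T_{cn}F \to P_n \circ F \to T_nF$ under $F$, which are compatible up to homotopy as $n$ varies
and define inverse pro-isomorphisms. If $c=1$ they are equivalences.
\end{lemma}
\begin{proof}
By the classification of homogeneous functors, a smash product of spectrum-valued homogeneous
functors of degrees $i$ and $j$ is homogeneous of degree $i+j$.
Hence $\Sigma^\infty F^{\wedge r}$ is $cr$-polynomial, as is
$(\partial_r \wedge F^{\wedge r})_{h\Sigma_r}$. By induction $P_n \circ F$ is $cn$-polynomial,
which gives the first map. By (T3), $F \to P_n \circ F$ is a $T_n$-equivalence, which gives the
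second. Each compatibility asserts that two maps under $F$ into an $m$-polynomial functor agree,
where the map from $F$ to the source is a $T_m$-equivalence. So it follows from the
universal property of $T_m$.
\end{proof}

\subsection{Partitions and decompositions}
Let $R(V)=O(V \oplus \rr^\infty)/O(V)$, the fibre of $BO(V) \to T_0BO(V)=BO$.
Then $R$ and $BO(-)$ have the same derivatives in positive degrees.
The space $R(V)$ is connected for $V \neq 0$, and $R(\rr) \simeq SO$.

Order the partitions of a finite non-empty set $S$ by coarsening, with least element $\hat 0$
and greatest element $\hat 1$. The \textbf{partition complex} $K(S)$ is the nerve of this poset
modulo the chains which do not contain both $\hat 0$ and $\hat 1$.
If $|S|=n$ we call it $K_n$. It is equivalent to a wedge of $(n-1)$-spheres.

Let $W \neq 0$ be an inner product space over $\kk=\rr$, $\cc$ or $\hh$.
Let $\dcal(W)$ be the topological poset of unordered orthogonal decompositions of $W$ into
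non-zero subspaces, ordered by coarsening. Its greatest element is $\hat 1=\{W\}$ and the other
elements are called \textbf{proper}. The \textbf{decomposition complex} is
\[
L(W)=|\dcal(W)| \big/ |\dcal(W) \setminus \{\hat 1\}|.
\]
It is a finite equivariant complex for the isometry group of $W$.
We put $L_n^\kk=L(\kk^n)$ and $L_n=L_n^\rr$. Note that $L_1^\kk=S^0$.

\begin{theorem}\label{thm:quoted}
The following statements hold.
\begin{enumerate}
\item \textup{(\cite{johnson, AM99})} There is an equivalence $\partial_n \simeq DK_n$ of spectra
with $\Sigma_n$-action.
\item \textup{(\cite{arone02})} There is an equivalence
$\Theta_nR \simeq DL_n \wedge S^{\ofr(n)}$ of spectra with $O(n)$-action.
\item \textup{(\cite{AM99}, see also \cite[Section 1]{kuhn})} The spectrum
$(\partial_n \wedge (S^1)^{\wedge n})_{h\Sigma_n}$ is mod $p$ acyclic unless $n=p^k$.
In that case its first mod $p$ homology is in degree $2p^k-2k-1$.
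\end{enumerate}
\end{theorem}

\subsection{The stable resolution}
The monad $Q$ gives a cosimplicial space $Q^{\bullet+1}X$ under $X$.
If $X$ is $k$-connected with $k \geqslant 1$, then
\begin{equation}\label{eq:freud}
X \lra \tot_sQ^{\bullet+1}X \quad \text{is $((s+2)k+1)$-connected,}
\end{equation}
see \cite{carlsson91, AK98, BH}.

\begin{definition}
For a connected based space $X$ let $A_sX=\tot_s\big((Q^{\bullet+1}X)^\wedge_p\big)$.
We call $\{A_sX\}$ the \textbf{stable resolution tower} of $X$.
\end{definition}

\begin{lemma}\label{lem:retract}
Suppose the unit $\eta \colon X \to QX$ has a left homotopy inverse $r$.
Then $A_{s+1}X \to A_sX$ is homotopic to the composite
\[
A_{s+1}X \lra A_0X=(QX)^\wedge_p \overset{r}{\lra} X^\wedge_p \lra A_sX.
\]
\end{lemma}
\begin{proof}
Write $\tot_{s+1}$ as a limit over the non-empty subsets of $\{0,\dots,s+1\}$.
Separating off the innermost copy of $Q$ gives a commutative square
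\[
\xymatrix{
A_{s+1}X \ar[r] \ar[d] & A_sX \ar[d]^{A_s\eta} \\
(QX)^\wedge_p \ar[r] & A_s(QX).
}
\]
Now compose with $A_sr$.
\end{proof}

\section{The comparison theorem}\label{sec:main}

\subsection{Motivation}
A Taylor tower and a stable resolution tower both assemble a space from infinite loop spaces.
The Taylor tower has much smaller layers, but its formal properties are obscure.
For the stable resolution the situation is reversed, as Lemma \ref{lem:retract} illustrates.
A pro-isomorphism allows us to use the strengths of both.
Since it is preserved by every functor on the homotopy category, it also gives information about
invariants, such as non-connective homology theories, which are not controlled by connectivity.

\subsection{The main theorem}
Given $F$ and $V$, we write $\That_n$ for the $p$-completion of the base point component of
$T_nF(V)$. In our examples this component is nilpotent by (T2).

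\begin{theorem}\label{thm:main}
Let $F$ have stable degree at most $c$, or let $F=R$ and $c=2$.
Suppose that $X=F(V)$ is connected. For $s \geqslant 0$ there are maps under $X$
\[
\That_{cp^{s+1}} \overset{\alpha_s}{\lra} A_sX \overset{\beta_s}{\lra} \That_{s+1}
\]
in the homotopy category of based spaces with the following properties.
\begin{enumerate}
\item They commute with the maps in the towers and define inverse isomorphisms between the
pro-objects $\{\That_n\}$ and $\{A_sX\}$.
\item The map $\alpha_s$ lifts to $A_{s+1}X$.
\item If two maps $Z \to X$ become homotopic in $\That_{cp^s}$, then they become homotopic
in $A_sX$.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition \ref{prop:compare} proves this for $R$. It also proves it, with $c=1$, for the tower
$\{(P_nX)^\wedge_p\}$ of any connected space $X$. For $F$ of stable degree at most $c$ we compose
with the maps of Lemma \ref{lem:interleave}.
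\end{proof}

\begin{theorem}\label{thm:infloop}
In the situation of Theorem \ref{thm:main}, assume that $X$ is a homotopy retract of an infinite
loop space. Then $X^\wedge_p \to \That_{cp}$ has a left homotopy inverse $\rho$, and for every
$n \geqslant 1$ the map $\That_{cp^n} \to \That_n$ is homotopic to
\[
\That_{cp^n} \lra \That_{cp} \overset{\rho}{\lra} X^\wedge_p \lra \That_n.
\]
In particular the tower is pro-isomorphic to the constant tower on $X^\wedge_p$.
\end{theorem}
\begin{proof}
The hypothesis provides a map $r$ as in Lemma \ref{lem:retract}. Put $\rho=r\alpha_0$.
Since $\alpha_{n-1}$ lifts to $A_nX$, that lemma shows that $\alpha_{n-1}$ is the composite
$\That_{cp^n} \to \That_{cp} \to X^\wedge_p \to A_{n-1}X$. Now compose with $\beta_{n-1}$.
The composite $\beta_{n-1}\alpha_{n-1}$ is the map in the tower, by
Proposition \ref{prop:compare} and the proof of Lemma \ref{lem:interleave}.
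\end{proof}

\begin{corollary}
In the situation of Theorem \ref{thm:main}, a class in $\pi_*X$ which is non-zero in the
$s^{th}$ stage of the mod $p$ Bousfield--Kan tower is non-zero in $\pi_*T_{cp^s}F(V)$.
That is, the lines $0,\dots,s$ of the unstable Adams spectral sequence are detected by a single
stage of the Taylor tower, in all degrees.
\end{corollary}
\begin{proof}
The map of monads $Q \to \Omega^\infty(\h\!\ff_p \wedge -)$ gives a map under $X$ from $A_sX$
to that stage. Apply part 3 of Theorem \ref{thm:main}.
\end{proof}

For $BO$ at the prime $2$ the reindexing is logarithmic in both directions.

\begin{theorem}\label{thm:BO}
Let $p=2$ and $F=R$.
\begin{enumerate}
\item Let $V \neq 0$, $j \geqslant 1$ and $x \in \pi_jR(V)$.
If $x$ vanishes in $\That_{2^{s+1}}$, then it vanishes in $A_sR(V)$.
If $x$ vanishes in $A_sR(V)$, then it vanishes in $\That_{2^s}$.
\item For all $j \geqslant 2$ and $n \geqslant 1$, the maps
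\[
\pi_jT_2BO(\rr) \lra \pi_jT_0BO(\rr)
\quad \text{and} \quad
\pi_jT_{4n}BO(\rr) \lra \pi_jT_nBO(\rr)
\]
are zero after localisation at $2$.
\end{enumerate}
\end{theorem}
The proof is in Section \ref{sec:atTwo}. We now give some examples.

\begin{ex}
For any connected $X$, the functor $V \mapsto S^V \wedge X$ has stable degree at most one,
and its tower at $V=0$ is $\{P_nX\}$ by Lemma \ref{lem:interleave}.
So Theorem \ref{thm:infloop} applies to the Goodwillie towers of $K(\zz,q)$, $K(\zz/p,q)$, $BO$
and $QZ$, for $q \geqslant 1$ and $Z$ connected. For such an $X$ and any homology theory $E$,
the tower $\{E_*((P_nX)^\wedge_p)\}$ is pro-constant with value $E_*(X^\wedge_p)$.

It is necessary to work at one prime. By Theorem \ref{thm:quoted}, the map
$\pi_*P_nS^1 \to \pi_*QS^1$ is onto the $p$-torsion for every $p>n$.
So there is no $n$ for which $P_nS^1 \to P_1S^1$ factors through $S^1$ integrally.
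\end{ex}

\begin{ex}
The functors $S^{cV}$ and $(S^{cV})_{hO(c)}$ considered in \cite{barnes} have stable degree at
most $c$. So does the Stiefel manifold $O(V \oplus \rr^c)/O(V)$, by the filtration recalled in
the proof of Proposition \ref{prop:setup}. Taking $V=\rr$, we find that the orthogonal tower of
the group $SO(c+1)$ is pro-isomorphic to its stable resolution tower.
\end{ex}

\begin{ex}
At the prime $2$ the only layers of $BO(-)$ are in degrees $0,1,2,4,8,\dots$, see
Lemma \ref{lem:basedim}. Number these consecutively. Theorem \ref{thm:BO} says that at $V=\rr$
any composite of two successive maps in the tower is zero on $\pi_j$ for $j \geqslant 2$.
Hence the $E_3$-page of the $2$-local homotopy spectral sequence vanishes in total degrees at
least two.

The $E_2$-page does not vanish. The first layer is $Q\rr P^\infty$, which is rationally trivial,
so the groups $\pi_{4i}BO$ detected by the Pontryagin classes must support differentials of
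length two. The same classes show that $c=2$ cannot be replaced by $c=1$ in
Theorem \ref{thm:main}. Thus the differentials in the rational tower, as described in
\cite[Section 1]{KRW}, are already as long as any in the $2$-local tower at $V=\rr$.
\end{ex}

\begin{rmk}
For the circle, \cite{behrens, kuhn} show that $pn$ can replace $p^n$ in
Theorem \ref{thm:infloop} on homotopy groups. We do not know whether this holds for all infinite
loop spaces. For $BO$ at odd primes we prove only the bound of Theorem \ref{thm:infloop}.
\end{rmk}

\section{Fixed points}\label{sec:fixed}

\subsection{Partition complexes}
The fixed points of $p$-groups on $K_n$ are known in detail \cite{ADL16, AB}.
We need only the following estimate, and we include a proof as a model for the next subsection.

\begin{proposition}\label{prop:partition}
If a finite $p$-group $P$ acts on a set $S$ with $n$ elements, then
$\conn K(S)^P \geqslant \log_pn$.
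\end{proposition}
\begin{proof}
We use induction on $n$ and assume that the action is faithful.
If $P$ is trivial, then $\conn K(S)=n-1 \geqslant \log_pn$.
Otherwise choose a central element $z$ of order $p$.
Let $\tcal$ be the set of $P$-invariant partitions into $p$ blocks which are permuted cyclically
by $z$. Such a partition has no invariant strict coarsening other than $\hat 1$.
Let $K' \subseteq K(S)^P$ consist of the chains which avoid $\tcal$.

For $\tau \in \tcal$ choose a block $S_\tau$, with stabiliser $P_\tau$.
The $P$-invariant refinements of $\tau$ correspond to the $P_\tau$-invariant partitions
of $S_\tau$. Hence
\[
K(S)^P/K' \cong \bigvee_{\tau \in \tcal} \Sigma K(S_\tau)^{P_\tau},
\]
which has no homology below degree $1+\log_p(n/p)$.

It remains to see that $K'$ is contractible. If $\hat 0 \in \tcal$ it is a point.
Otherwise it is the double suspension of the poset of invariant partitions outside
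$\tcal \cup \{\hat 0,\hat 1\}$. This poset contains the partition $\varepsilon$ into orbits
of $z$, and is contracted by $\lambda \leqslant \lambda \vee \varepsilon \geqslant \varepsilon$.
\end{proof}

\subsection{Decomposition complexes}
Let a compact Lie group $P$ act orthogonally on a real vector space $W \neq 0$, and let $N$ be a
closed normal subgroup. Let $\dcal(W;P,N)$ be the poset of $P$-invariant decompositions in which
every summand is $N$-invariant, and let $L(W;P,N)$ be its nerve modulo the nerve of its proper
part. Thus $L(W;P,1)=L(W)^P$.

We shall use two operations on decompositions: isotypic refinement and summing over orbits.
They were used for complex decompositions in \cite{BJLSW} and \cite[Section 2]{AL17}.
As explained there, each space of $P$-invariant chains is a finite disjoint union of orbits of the
centraliser $C$ of $P$ in $O(W)$. Both operations commute with $C$, so they are continuous.

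\begin{lemma}\label{lem:recursion}
With this notation the following hold.
\begin{enumerate}
\item If $W$ is not isotypic as a representation of $N$, then $L(W;P,N)$ is contractible.
\item If $W$ is a sum of $r$ copies of an irreducible representation of $P$ with endomorphism
algebra $\kk$, then $L(W;P,P) \cong L_r^\kk$.
\item Let $N'$ be normal in $P$ and contain $N$ with index $p$. There is a cofibre sequence
\[
L(W;P,N') \lra L(W;P,N) \lra
\bigvee_\tau \Sigma\, C_+ \wedge_{C_\tau} L(W_\tau;P_\tau,N).
\]
Here the wedge is finite, $P_\tau$ has index $p$ in $P$, $W_\tau$ is a subspace of dimension
$(\dim W)/p$, and $\dim C/C_\tau=\dim \ofr(W)^P-\dim \ofr(W_\tau)^{P_\tau}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For part 1, the $N$-isotypic decomposition $\varepsilon$ is proper and $P$-invariant.
Let $\lambda \wedge \varepsilon$ be obtained by splitting each summand of $\lambda$ into its
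isotypic pieces. Then $\lambda \geqslant \lambda \wedge \varepsilon \leqslant \varepsilon$
contracts the proper part of the poset. Part 2 is Schur's lemma.

For part 3, let $\tcal \subseteq \dcal(W;P,N)$ consist of the decompositions into $p$ summands
which are permuted transitively by $N'$. It is a finite union of $C$-orbits and its elements are
maximal among the proper elements of $\dcal(W;P,N)$.
Summing the subspaces in each $N'$-orbit gives a coarsening $\lambda \leqslant \lambda/N'$.
This deforms the poset of proper decompositions outside $\tcal$ onto the proper part of
$\dcal(W;P,N')$. So the chains which avoid $\tcal$ form a subspace equivalent to $L(W;P,N')$.

Choose one $\tau$ in each $C$-orbit of $\tcal$, with stabiliser $C_\tau$.
Let $W_\tau$ be a summand of $\tau$ and $P_\tau$ its stabiliser in $P$.
The refinements of $\tau$ in $\dcal(W;P,N)$ form a copy of $\dcal(W_\tau;P_\tau,N)$,
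which identifies the quotient. Finally, the Lie algebra of $C$ is $\ofr(W)^P$, and that of
$C_\tau$ is $(\bigoplus_{U \in \tau}\ofr(U))^P \cong \ofr(W_\tau)^{P_\tau}$.
\end{proof}

By the Serre spectral sequence, any based $C_\tau$-complex $K$ satisfies
\begin{equation}\label{eq:serre}
\conn(C_+ \wedge_{C_\tau}K) \geqslant \conn K, \qquad
\hdim(C_+ \wedge_{C_\tau}K) \leqslant \hdim K+\dim C/C_\tau.
\end{equation}
So Lemma \ref{lem:recursion} reduces questions about fixed points to questions about the
spaces $L_r^\kk$.

\subsection{Connectivity}

\begin{lemma}\label{lem:baseconn}
For $r \geqslant 2$ and $\kk=\rr$, $\cc$ or $\hh$ we have $\conn L_r^\kk \geqslant r$.
\end{lemma}
\begin{proof}
Let $U$ be the complement of the base point in the compact space $L_r^\kk$.
Each $u \in U$ lies in the interior of a unique simplex
$\lambda_i<\dots<\lambda_0=\hat 1$, and we put $\lambda(u)=\lambda_i$.
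Let $\sfr$ be the real vector space of traceless self-adjoint operators on $\kk^r$.
Consider the closed subspace
\[
E=\{(u,a) \in U \times \sfr \mid a \text{ preserves each summand of } \lambda(u)\}.
\]
If $a \neq 0$, its eigenspaces form a proper decomposition. The argument for part 1 of
Lemma \ref{lem:recursion} shows that the fibre of $E \to \sfr$ over $a$ has contractible one-point
compactification. The fibre over $0$ is $U$. So the Leray spectral sequence with compact supports
gives $\h^*_c(E;\ff_p) \cong \widetilde{\h}^*(L_r^\kk;\ff_p)$.

Now stratify $E$ by the finitely many orbits of chains. The stratum of
$\lambda_i<\dots<\lambda_0$ is a vector bundle of rank $i+d$ over a closed manifold, where $d$ is
the dimension of the space of $a \in \sfr$ which preserve each summand of $\lambda_i$.
We always have $d \geqslant r-1$, and if $i=0$ then $d \geqslant r-1+\binom{r}{2}$.
So $i+d \geqslant r$, and no stratum has compactly supported cohomology below degree $r$.
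\end{proof}

\begin{proposition}\label{prop:conn}
If $P \subseteq O(n)$ is a finite $p$-group, then $\conn L_n^P \geqslant \log_p(n/2)$.
\end{proposition}
\begin{proof}
We show that $\conn L(W;P,N) \geqslant \log_p(n/2)$ whenever $P$ is a finite $p$-group,
$N$ is an abelian normal subgroup and $\dim W=n$. The induction is on $[P:N]$ and follows the
classical proof that representations of $p$-groups are monomial.

We may assume that $P$ acts faithfully and that $W$ is $N$-isotypic.
Then $N$ is cyclic and $W$ is a sum of copies of a faithful irreducible representation $I$
of $N$, with $\dim I \leqslant 2$. If $N=P$, the space is $L_r^\kk$ with $r \geqslant n/2$,
and $\conn L_r^\kk \geqslant r-1 \geqslant \log_pr$.

Suppose $N \neq P$. For any choice of $N'$ in part 3 of Lemma \ref{lem:recursion}, the third term
satisfies the required bound, by induction and (\ref{eq:serre}).
If the centraliser of $N$ in $P$ is larger than $N$, then its image in $P/N$ meets the centre of
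$P/N$ non-trivially. So we can choose $N'$ inside that centraliser. Then $N'$ is abelian and the
first term satisfies the bound by induction.

Otherwise $P/N$ embeds in the group of automorphisms of $N$ which preserve the isomorphism class
of $I$. The only such automorphisms are the identity and inversion. So $p=2$ and $[P:N]=2$,
and we take $N'=P$. The first term is contractible unless $W$ is a sum of $r$ copies of an
irreducible representation of $P$, when it is $L_r^\kk$. That irreducible representation is a
summand of $\mathrm{Ind}_N^PI$, so $n \leqslant 4r$.
If $r \geqslant 2$, Lemma \ref{lem:baseconn} gives
\[
\conn L_r^\kk \geqslant r \geqslant \log_2(2r) \geqslant \log_2(n/2).
\]
If $r=1$ there is nothing to prove unless $n=4$. In that case $W=\mathrm{Ind}_N^PI$, so
$\dcal(W;P,N)$ has a proper element and $L(W;P,N)$ is connected, as required.
\end{proof}

\subsection{Dimension at the prime two}
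In this subsection $p=2$. The next lemma is implicit in \cite{arone02}.

\begin{lemma}\label{lem:basedim}
The space $L_r$ is mod $2$ acyclic unless $r$ is a power of $2$.
If $G$ is the isometry group of $\kk^r$, then $\hdim L_r^\kk \leqslant \dim G+\log_2r$.
\end{lemma}
\begin{proof}
For $\kk=\cc$ or $\hh$, the stabiliser of a chain $\lambda_i<\dots<\lambda_0$ has dimension
at least $i+1$, so $L_r^\kk$ has dimension less than $\dim G$.

Let $\kk=\rr$ and suppose that $L_r$ is not acyclic. By Theorem \ref{thm:quoted},
$e=\conn \Theta_rR$ is equal to $\dim O(r)-\hdim L_r$. As $\pi_0O(r)$ is a $2$-group,
$\conn \dd_rR(V)=e+r\dim V$. The fibre sequence $S^V \to R(V) \to R(V \oplus \rr)$ and
Lemma \ref{lem:interleave} give a fibre sequence of spectra
\[
(\partial_r \wedge (S^1)^{\wedge r})_{h\Sigma_r} \lra \dd_rR(\rr) \lra \dd_rR(\rr^2).
\]
So the first term has non-zero homology in degree $e+r$. By Theorem \ref{thm:quoted} again,
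$r=2^k$ and $e \geqslant 2^k-2k-1 \geqslant -k$.
\end{proof}

For a compact Lie group $G$ with maximal torus $T$, a \textbf{Sylow $p$-subgroup} of $G$ means the
preimage in $N_GT$ of a Sylow $p$-subgroup of $N_GT/T$. If $S$ is such a subgroup, then the Euler
characteristic of $G/S$ is prime to $p$. We write $W_GH=N_GH/H$.

\begin{proposition}\label{prop:dim}
Let $n=2^k$ and let $H$ be a closed subgroup of a Sylow $2$-subgroup of $G=O(n)$. Then
$\hdim L_n^H \leqslant k+\dim W_GH$.
\end{proposition}
\begin{proof}
Suppose first that $P/N$ is a finite $2$-group and that $W$ is a sum of $r$ irreducible
representations of $N$. We claim that
\begin{equation}\label{eq:dim}
\hdim L(W;P,N) \leqslant \log_2r+\dim \ofr(W)^P.
\end{equation}
We may assume that $W$ is $N$-isotypic. If $N=P$, this is Lemma \ref{lem:basedim}.
Otherwise apply part 3 of Lemma \ref{lem:recursion} with any $N'$.
There are at most $r$ irreducible summands of $W$ over $N'$, and $r/2$ of $W_\tau$ over $N$.
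So the claim follows from (\ref{eq:serre}) by induction on $[P:N]$.

Now let $H_0$ be the identity component of $H$, and let $N$ be the preimage in $H \cap T$ of the
odd part of the finite abelian group $(H \cap T)/H_0$. Then $N$ is abelian and normal in $H$, and
$H/N$ is a finite $2$-group. The orbits of $N$ on the summands of an $H$-invariant decomposition
$\lambda$ have odd size. Since $n$ is a power of $2$, it follows that $\lambda/N$ is proper
whenever $\lambda$ is. Hence $L_n^H \simeq L(\rr^n;H,N)$.

If $H$ is finite, then $\dim W_GH=\dim \ofr(n)^H$ and we use (\ref{eq:dim}) with $r \leqslant n$.
If $H$ is infinite, we may assume that $\rr^n$ is $N$-isotypic. Then $N$ is a circle and $r=n/2$.
Since $\dim W_GH=\dim(\ofr(n)/\hfr)^H \geqslant \dim \ofr(n)^H-1$,
the result again follows from (\ref{eq:dim}).
\end{proof}

\section{Spectra built from orbits}\label{sec:borel}
For a compact Lie group $G$, let $\bcal_G$ be the stable category of $p$-complete spectra with a
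$G$-action, with the underlying equivalences. We regard a based $G$-space as an object of
$\bcal_G$ through its completed suspension spectrum, and write $[-,-]$ for homotopy classes of
maps in $\bcal_G$. Let $\hcal$ be the class of retracts of finite wedges of orbits $G/H_+$.

\subsection{Consequences of the fixed point estimates}

\begin{lemma}\label{lem:segal}
Let $K$ be a finite based $G$-complex with $\conn K^P \geqslant a$ for every finite $p$-subgroup
$P$ of $G$. Then $[\Sigma^iC,K]=0$ for all $C \in \hcal$ and $i<a$. In particular,
\begin{equation}\label{eq:negative}
[C,\Sigma^iC']=0 \quad \text{for all } C,C' \in \hcal \text{ and } i>0.
\end{equation}
\end{lemma}
\begin{proof}
Put $E=(\Sigma^\infty K)^\wedge_p$. We must show that $\pi_iE^{hH}=0$ for $i<a$ and every closed
subgroup $H$. If $H$ is a finite $p$-group, then Carlsson's theorem \cite{carlsson84} and the
tom Dieck splitting identify $E^{hH}$ with the $p$-completion of
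$\bigvee_{(P)}\Sigma^\infty(K^P)_{hW_HP}$. So its homotopy groups are finitely generated
$\zz_p$-modules which vanish below degree $a$.

In general let $S$ be a Sylow $p$-subgroup of $H$. The Becker--Gottlieb transfer for $H/S$ shows
that $E^{hH}$ is a retract of $E^{hS}$. There is an increasing sequence of finite $p$-subgroups
$P_m$ of $S$ whose union meets every component and contains all $p$-power torsion of the identity
component. The fibre of $\mathrm{colim}\, BP_m \to BS$ is a product of copies of $K(\zz[1/p],1)$,
so it is mod $p$ acyclic. Hence $E^{hS} \simeq \lim E^{hP_m}$.
The $\lim^1$ terms vanish by compactness, which gives the result.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $p=2$, $n=2^k$ and $G=O(n)$. Then $[L_n,\Sigma^iC]=0$ for all $C \in \hcal$ and $i>k$.
\end{lemma}
\begin{proof}
Give $L_n$ the structure of a finite $G$-CW complex and let $q \colon L_n \to M$ collapse the
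$k$-skeleton. We show that $q$ is null in $\bcal_G$. Then $L_n$ is a retract of its $k$-skeleton
and (\ref{eq:negative}) finishes the proof.

We work first with $2$-local genuine $G$-spectra. Let $S$ be a Sylow $2$-subgroup, let
$\chi \in \pi_0^GS^0$ be the equivariant Euler characteristic of $G/S$, and put
$E=(DL_n \wedge M)[\chi^{-1}]$. If $H$ is not subconjugate to $S$, then $\chi$ has degree zero on
$H$-fixed points, so the geometric fixed points $\Phi^HE$ are trivial.
Otherwise $\Phi^HE$ is a localisation of $D(L_n^H) \wedge M^H$. Since $M^H$ has no homology below
degree $k+1$, Proposition \ref{prop:dim} shows that $\Phi^HE$ is $(1-\dim W_GH)$-connective.

Well-order the conjugacy classes of closed subgroups, first by dimension and then by number of
components, so that each initial segment is a family. By isotropy separation and the Adams
isomorphism \cite[Chapters II and V]{LMS}, $E^G$ has an exhaustive filtration with quotients
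$(S^{\mathfrak{w}} \wedge \Phi^HE)_{hW_GH}$, where $\mathfrak{w}$ is the Lie algebra of $W_GH$.
These are all $1$-connective. So $\pi_0^GE=0$ and $q$ is annihilated by a power of $\chi$.
As $\chi$ has odd underlying degree, it is invertible in $\bcal_G$.
\end{proof}

\subsection{Filtrations}
Condition (\ref{eq:negative}) says that $\hcal$ generates a weight structure in the sense of
\cite{bondarko}. We prove the two consequences that we need.

\begin{lemma}\label{lem:weights}
Let $\ast=M_{-1} \to M_0 \to M_1 \to \cdots$ be an eventually constant sequence in $\bcal_G$
with colimit $M$. Suppose that $M_i/M_{i-1} \simeq \Sigma^iC_i$ with $C_i \in \hcal$, and let
$C_\bullet$ be the resulting chain complex in the homotopy category. Fix $s \geqslant 0$.
\begin{enumerate}
\item If $[\Sigma^iC,M]=0$ for all $C \in \hcal$ and $i \leqslant s$, then $M_s \to M_{s+1}$
is null.
\item If $[M,\Sigma^iC]=0$ for all $C \in \hcal$ and $i>s$, then $C_\bullet$ is the sum of a
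contractible complex and a complex which vanishes above degree $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
In part 1 the hypothesis gives $[M_s,M]=0$. By (\ref{eq:negative}) we have
$[M_s,\Sigma^{-1}M/M_{s+1}]=0$. So $[M_s,M_{s+1}]=0$.

For part 2, suppose that the sequence is constant from $M_m$ onwards, with $m>s$.
Consider the cofibre sequence
\[
M/M_{m-2} \overset{f}{\lra} \Sigma^mC_m \overset{d}{\lra} \Sigma^mC_{m-1}.
\]
By hypothesis $f$ is null on $M$, so it factors through $\Sigma M_{m-2}$.
Hence it is null by (\ref{eq:negative}). Thus $d$ is split injective, with a complement
$C' \in \hcal$ such that $M/M_{m-2} \simeq \Sigma^{m-1}C'$.
So $C_\bullet$ is the sum of the contractible complex $C_m \to C_m$ and the complex of the shorter
sequence $M_0 \to \dots \to M_{m-2} \to M$. We conclude by induction on $m$.
\end{proof}

\section{The derivatives of the resolution}\label{sec:resolution}
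From now on we treat two cases together.
\begin{itemize}
\item In \textbf{Case I}, $X$ is any connected based space and $\That_n=(P_nX)^\wedge_p$.
We put $c=1$, $G=\Sigma_n$ and $J_n=K_n$, and apply Goodwillie calculus to the cosimplicial
functor $Q^{\bullet+1}$.
\item In \textbf{Case II}, $X=R(V)$ with $V \neq 0$ and $\That_n=(T_nR(V))^\wedge_p$.
We put $c=2$, $G=O(n)$ and $J_n=L_n$, and apply orthogonal calculus to the cosimplicial
functor $Q^{\bullet+1}R$.
\end{itemize}
Let $Y^\bullet=(Q^{\bullet+1}X)^\wedge_p$, so that $A_sX=\tot_sY$.
Let $Y_n^\bullet$ be the $n^{th}$ approximation of the cosimplicial functor, evaluated at $X$ or
$V$ and completed in each degree. Let $\Theta_n^\bullet$ be its $n^{th}$ derivative, a cosimplicial
spectrum with $G$-action. Finally let $\ee_n^\bullet$ be the $p$-completion of
\[
(\Theta_n^\bullet \wedge X^{\wedge n})_{h\Sigma_n}
\quad \text{or} \quad
(\Theta_n^\bullet \wedge S^{nV})_{hO(n)}.
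\]
In Case I the next result is essentially contained in \cite{AK98}.

\begin{proposition}\label{prop:setup}
In both cases the following hold.
\begin{enumerate}
\item Each $\Theta_n^s$ is a finite wedge of spectra of the form $D(G/H_+) \wedge S^{\gfr}$.
\item We have $Y_0 \simeq \ast$ and $Y \simeq \lim Y_n$. There are fibre sequences of
cosimplicial spaces
\[
Y_n \lra Y_{n-1} \overset{\kappa}{\lra} \Omega^\infty\Sigma\ee_n
\]
in which $\kappa$ is null in each cosimplicial degree.
\item For $s \geqslant n-1$ the coaugmentation induces equivalences
$\That_n \simeq \tot_sY_n$ and $DJ_n \wedge S^{\gfr} \simeq \tot_s\Theta_n^\bullet$.
\end{enumerate}
\end{proposition}
\begin{proof}
We start with Case II. Miller \cite{miller} filters the Stiefel manifold
$O(V \oplus \rr^d)/O(V)$, naturally in $V$, with quotients the Thom spaces of
$\ofr(m) \oplus (\rr^m \otimes V)$ over the Grassmannians of $m$-planes in $\rr^d$.
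The suspension spectrum of the $m^{th}$ quotient is $m$-homogeneous.
So applying $T_{m-1}$ gives a natural stable retraction from the $m^{th}$ stage to the previous
one, as in \cite{arone01}. Letting $d$ tend to infinity, we obtain a natural splitting
\[
\Sigma^\infty R(V) \simeq \bigvee_{m \geqslant 1}(S^{\ofr(m)} \wedge S^{mV})_{hO(m)}.
\]
For connected spaces $Z$ there is also the natural Snaith splitting
$\Sigma^\infty QZ \simeq \bigvee_{r \geqslant 1}\Sigma^\infty(Z^{\wedge r})_{h\Sigma_r}$,
see \cite[Section 2]{kuhn}. The approximations at $V \neq 0$ and the derivatives depend only on
values at non-zero vector spaces, where this splitting applies.

Functors of the form $(S^{\hfr} \wedge S^{nV})_{hH}$, with $H$ closed in $O(n)$, are closed under
smash products and extended powers. By induction $\Sigma^\infty Q^sR$ is a wedge of such functors,
with finitely many for each $n \geqslant 1$. The derivative of such a functor is
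$G_+ \wedge_HS^{\hfr} \simeq D(G/H_+) \wedge S^{\gfr}$, which proves part 1.
The summands of degree $n$ are $(n\dim V)$-connective. Hence $Q^{s+1}R$ is the product of its
layers, and these are connected infinite loop spaces.
The fibre sequences come from (T2) and are preserved by completion.
Since $Y_n^s \to Y_{n-1}^s$ has a section, $\kappa^s$ is null. This proves part 2.
Case I is the same, with the Snaith splitting alone.

Before completion, part 3 follows from (\ref{eq:freud}), (T1), (T3) and
Theorem \ref{thm:quoted}. The complex $J_n$ has dimension at most $\dim G+n-1$.
So the $n^{th}$ layer of the tower of $X$ is the infinite loop space of a $1$-connective spectrum.
Induction over the principal fibrations (T2), whose classifying spaces are now simply connected,
shows that $\tot_sY_n$ is the $p$-completion of the $n^{th}$ stage.
\end{proof}

\begin{proposition}\label{prop:vanishing}
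Let $s \geqslant 0$.
\begin{enumerate}
\item If $n>cp^s$, then $\tot_{s+1}\ee_n \to \tot_s\ee_n$ is null.
\item In Case II with $p=2$ and $n \leqslant 2^s$, the cosimplicial abelian group
$\pi_t\ee_n^\bullet$ has no cohomology above degree $s$, for every $t$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M_i$ be the completion of $D(\tot_i\Theta_n^\bullet) \wedge S^{\gfr}$.
The fibre of $\tot_i\Theta_n^\bullet \to \tot_{i-1}\Theta_n^\bullet$ is the $i$-fold desuspension
of the $i^{th}$ normalised term, which is a retract of $\Theta_n^i$.
By Proposition \ref{prop:setup}, the $M_i$ form a sequence as in Lemma \ref{lem:weights}, with
colimit $J_n$. All the underlying spectra are dualisable. So the exact contravariant functor
\[
M \longmapsto \big((DM \wedge S^{\gfr} \wedge S^{nV})_{hG}\big)^\wedge_p,
\]
with $X^{\wedge n}$ in place of $S^{nV}$ in Case I, takes this sequence to the tower
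$\{\tot_i\ee_n\}$. It takes $C_\bullet$ to the normalised cochain complex of $\ee_n^\bullet$.

If $n>cp^s$, then $\conn J_n^P>s$ for all finite $p$-subgroups $P$, by
Propositions \ref{prop:partition} and \ref{prop:conn}.
So part 1 follows from Lemma \ref{lem:segal} and part 1 of Lemma \ref{lem:weights}.
Part 2 follows from part 2 of Lemma \ref{lem:weights}. Its hypothesis holds by
Lemma \ref{lem:upper} if $n$ is a power of $2$, and by Lemma \ref{lem:basedim} otherwise.
\end{proof}

\section{Comparing the towers}\label{sec:compare}

\subsection{A lifting lemma}
We have to pass through infinitely many layers without losing a cosimplicial degree at each one.
This is possible because the fibrations are trivial in each cosimplicial degree.

\begin{lemma}\label{lem:lifting}
Let $B' \to B \overset{\kappa}{\to} \Omega^\infty\Sigma E$ be a fibre sequence of cosimplicial
based spaces, where $E$ is a cosimplicial spectrum. Suppose that $\kappa^{s+1}$ and
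$\tot_{s+1}E \to \tot_sE$ are null.
\begin{enumerate}
\item Every point of $\tot_sB$ lifts to $\tot_sB'$.
\item Let $y_0,y_1 \in \tot_sB'$ be points which lift to $\tot_{s+1}B'$. Then every path between
their images in $\tot_sB$ lifts to a path from $y_0$ to $y_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take Reedy fibrant models with $B' \to B$ a fibration. Evaluation in degree $s+1$ gives a natural
map $\delta \colon \tot_sB \to \map(\partial\Delta^{s+1},B^{s+1})$.
The obstruction to lifting $e \in \pi_0\tot_sE$ to $\tot_{s+1}E$ lies in $\pi_s$ of the
$(s+1)^{st}$ normalised term. This group injects into $\pi_sE^{s+1}$, where the obstruction
becomes the class of $\delta e$, see \cite[Chapter X]{BK}.
Our hypothesis therefore shows that $e=0$ whenever $\delta e$ extends over $\Delta^{s+1}$.
The same holds for $\Sigma E$.

For $y \in \tot_sB$, the map $\delta(\kappa y)=\kappa^{s+1} \circ \delta y$ is null.
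So $\kappa y$ is zero in $\pi_0\tot_s\Sigma E$, which proves part 1.

The map $\tot_sB' \to \tot_sB$ is a principal fibration with group $\Omega^\infty\tot_sE$.
Transporting $y_0$ along the given path and comparing with $y_1$ gives a class
$e \in \pi_0\tot_sE$, and we must show that it is zero.
A null-homotopy of $\kappa^{s+1}$ trivialises the principal fibration $B'^{\,s+1} \to B^{s+1}$,
and so gives a projection $\phi \colon B'^{\,s+1} \to \Omega^\infty E^{s+1}$.
By naturality $\delta e$ is homotopic to $\phi \circ \delta y_1-\phi \circ \delta y_0$.
Both terms extend over $\Delta^{s+1}$, so $e=0$.
\end{proof}

\begin{corollary}\label{cor:lifting}
In Cases I and II, the map $A_sX=\tot_sY \to \tot_sY_{cp^s}$ has a homotopy section.
If two based maps $Z \to A_sX$ lift to $A_{s+1}X$ and become homotopic in $\tot_sY_{cp^s}$,
then they are homotopic.
\end{corollary}
\begin{proof}
By Propositions \ref{prop:setup} and \ref{prop:vanishing}, Lemma \ref{lem:lifting} applies to
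$Y_n \to Y_{n-1}$ for every $n>cp^s$. Its hypotheses are preserved by $\map_*(Z,-)$ for any
based space $Z$. We can therefore lift points, and paths with given ends, successively through the
tower of fibrations $\map_*(Z,\tot_sY_n)$ and so to its limit $\map_*(Z,A_sX)$.
For the section, take $Z=\tot_sY_{cp^s}$ and lift the identity map.
\end{proof}

\subsection{The pro-isomorphism}

\begin{proposition}\label{prop:compare}
The conclusions of Theorem \ref{thm:main} hold in Cases I and II.
Moreover, $\beta_s\alpha_s$ is the map in the tower, and the composite of $\alpha_s$ with
$A_sX \to \tot_sY_{cp^s}$ is the canonical map.
\end{proposition}
\begin{proof}
We identify $\That_n$ with $\tot Y_n$. By a canonical map we mean one obtained by lowering either
index in $\tot_sY_n$, where $s$ and $n$ may be infinite.
Let $\beta_s$ be the canonical map $\tot_sY \to \tot_sY_{s+1} \simeq \That_{s+1}$.
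These maps lie under $X$ and commute with the maps in the towers.
Using a section from Corollary \ref{cor:lifting}, let $\alpha_s$ be the composite
\[
\That_{cp^{s+1}} \lra \tot_{s+1}Y_{cp^{s+1}} \lra A_{s+1}X \lra A_sX.
\]
It lifts to $A_{s+1}X$ and its composite to $\tot_sY_{cp^s}$ is canonical.
Since $s+1 \leqslant cp^s$, it follows that $\beta_s\alpha_s$ is canonical.

Put $t=cp^{s+1}-1$, so that $t \geqslant s+1$. Consider the following three pairs of maps.
\begin{itemize}
\item The map $\alpha_s\beta_t \colon A_tX \to A_sX$ and the canonical map.
\item The composite $X \to \That_{cp^{s+1}} \to A_sX$ and the coaugmentation.
\item The two maps $\That_{cp^{s+2}} \to A_sX$ obtained from $\alpha_s$ and $\alpha_{s+1}$.
\end{itemize}
In each pair both maps lift to $A_{s+1}X$, and they agree in $\tot_sY_{cp^s}$.
By Corollary \ref{cor:lifting} they are homotopic. This proves parts 1 and 2 of the theorem.
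Part 3 also follows from that corollary, since a map $Z \to A_sX$ which factors through $X$
lifts to $A_{s+1}X$.
\end{proof}

\subsection{The tower of $BO$ at the prime two}\label{sec:atTwo}
For the rest of the paper we are in Case II with $p=2$.

\begin{lemma}\label{lem:injective}
For $n \leqslant 2^s$ and $j \geqslant 1$, the map $\pi_j\That_n \to \pi_j\tot_sY_n$ is injective.
\end{lemma}
\begin{proof}
By part 2 of Proposition \ref{prop:setup}, for $t \geqslant 2$ there are short exact sequences of
cosimplicial abelian groups
\[
0 \lra \pi_t\ee_m^\bullet \lra \pi_tY_m^\bullet \lra \pi_tY_{m-1}^\bullet \lra 0.
\]
So Proposition \ref{prop:vanishing} shows that $\pi_tY_n^\bullet$ has no cohomology above
degree $s$. Suppose that $x \in \pi_j\tot Y_n$ vanishes in $\tot_{i-1}Y_n$ for some $i>s$.
Its image in $\tot_iY_n$ comes from a normalised $i$-cochain of $\pi_{i+j}Y_n^\bullet$.
This is a cocycle, because the class lifts to $\tot_{i+1}Y_n$. Hence it is a coboundary and $x$
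vanishes in $\tot_iY_n$. The tower $\{\tot_iY_n\}$ is eventually constant, so $x$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BO}]
The first assertion of part 1 is part 3 of Theorem \ref{thm:main}.
If $x$ vanishes in $A_sR(V)$, then it vanishes in $\tot_sY_{2^s}$, and hence in $\That_{2^s}$ by
Lemma \ref{lem:injective}.

For part 2 take $V=\rr$, so that $X \simeq SO$ is an infinite loop space.
We use the fibre sequences
\[
T_nR(\rr) \lra T_nBO(\rr) \lra BO.
\]
A class in $\pi_*X$ which vanishes in $\That_2$ vanishes in $A_0X=(QX)^\wedge_2$, and hence in
$X^\wedge_2$. As $\pi_*SO$ is finitely generated and has no odd torsion, the class is zero.
For $j \geqslant 2$ we have $\pi_jBO(\rr)=0$, so $\pi_jBO \to \pi_{j-1}X$ is injective.
Thus the connecting map $\pi_jBO \to \pi_{j-1}T_2R(\rr)$ is injective, and
$\pi_jT_2BO(\rr) \to \pi_jBO$ is zero.

It follows that any $y \in \pi_jT_{4n}BO(\rr)$ comes from a class
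$\tilde y \in \pi_jT_{4n}R(\rr)$. Choose $s$ with $2^s \leqslant n<2^{s+1}$.
By Lemma \ref{lem:basedim} we have $\That_n \simeq \That_{2^s}$.
Since $4n \geqslant 2^{s+2}$, we can apply $\alpha_s$ to the image of $\tilde y$.
The map $\alpha_s$ lifts to $A_{s+1}X$, so by Lemma \ref{lem:retract} the result comes from some
$x \in \pi_jX^\wedge_2$. By Proposition \ref{prop:compare}, $x$ and $\tilde y$ have the same image
in $\pi_j\tot_sY_{2^s}$. So by Lemma \ref{lem:injective} they have the same image in
$\pi_j\That_n$.

The layers are of finite type, so $\pi_j\That_n=\pi_jT_nR(\rr) \otimes \zz_2$.
We conclude that the image of $y$ in $\pi_jT_nBO(\rr) \otimes \zz_2$ comes from
$\pi_jBO(\rr) \otimes \zz_2=0$. The group $\pi_jT_nBO(\rr)$ is finitely generated,
so the image of $y$ is zero after localisation at $2$.
\end{proof}

\end{document}
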